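\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{conjecture}[lemma]{Conjecture}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\re}{\operatorname{Re}}
\allowdisplaybreaks

\begin{document}

\title{On sums of squares along real hypersurfaces\\ and the Baouendi--Huang Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Baouendi and Huang conjectured that a holomorphic map between Levi non-degenerate real hypersurfaces of the same signature $\ell>0$ either is CR transversal at every point or sends a whole open set into the target. We settle this conjecture. It is true in every codimension when the target is a hyperquadric, and it is false for general targets, already in codimension one. For general targets we prove a sharp substitute: a map from a hypersurface in $\C^n$ is CR transversal at a point if and only if its fiber through that point has dimension less than $n-\ell$. In particular, the conjecture holds for finite maps.

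The hyperquadric case follows from a theorem on sums of squares. If a non-zero difference of two Hermitian sums of squares vanishes on a hypersurface of signature $\ell$ and has at most $2\ell$ negative squares, then it is the product of a defining function and a single square $|h|^2$.
\end{abstract}

\section{Introduction}

Let $M=\{\rho=0\}\subset\C^n$ and $M'=\{\rho'=0\}\subset\C^N$ be smooth ($C^\infty$) real hypersurfaces. A holomorphic map $F$ sending $M$ into $M'$ satisfies
\begin{equation}\label{map eq}
\rho'\circ F=A\rho
\end{equation}
for a smooth real function $A$. If $M'$ is a hyperquadric, this equation takes the form
\begin{equation}\label{sos eq}
A\rho=-|G_1|^2-\cdots-|G_\nu|^2+|G_{\nu+1}|^2+\cdots+|G_R|^2
\end{equation}
with linearly independent holomorphic functions $G_j$. The \textit{rank} $R$ and the \textit{number of negative squares} $\nu$ depend only on $A\rho$. When $\rho$ is a Hermitian form and $A$ is a polynomial, Eq.(\ref{sos eq}) is the subject of Ebenfelt's sums of squares (SOS) conjecture~\cite{Eb} and of the Generalized SOS problem of Gao-Ng~\cite{GN}, who found gaps among the possible values of $R$ in all non-trivial signatures. A proof of Ebenfelt's conjecture has recently been given by Wang-Yue-Zhou~\cite{WYZ}.

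For a general hypersurface $M$, a more basic question about $A$ is whether it can vanish on $M$. The map $F$ is \textit{CR transversal} at $p\in M$ if $A(p)\neq0$, and this is a standing hypothesis in most rigidity theorems for such maps. Between strongly pseudoconvex hypersurfaces, the Hopf lemma makes every non-constant map transversal. Recall that the \textit{signature} of a Levi non-degenerate hypersurface is the smaller of the numbers of negative and positive eigenvalues of its Levi form. A target of positive signature may contain complex varieties, so a non-constant $F$ can be \textit{totally degenerate}, i.e. $\rho'\circ F\equiv0$. Baouendi and Huang conjectured that this is the only way in which the Hopf lemma can fail when the signatures agree.

\begin{conjecture}[Baouendi-Huang, see \cite{HZ1,HZ2}]\label{bh}
Let $M\subset\C^n$ and $M'\subset\C^N$, $3\leq n<N$, be connected real analytic Levi non-degenerate hypersurfaces of the same signature $\ell>0$. Let $F$ be a holomorphic map defined near $M$ with $F(M)\subset M'$. Then either $F$ is totally degenerate, or it is a CR transversal local embedding at every point of $M$.
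\end{conjecture}

Baouendi-Huang~\cite{BH} proved this when both hypersurfaces are hyperquadrics. Baouendi-Ebenfelt-Rothschild~\cite{BER} obtained transversality on a dense open set, and Ebenfelt-Son~\cite{ES} gave pointwise criteria in low codimension. For an arbitrary source and a hyperquadric target, Huang-Zhang~\cite{HZ2} proved the conjecture when $N-n<(n-1)/2$. The best result known to us is that of Huang-Zhu~\cite{HZhu}, which covers hyperquadric targets with $N-n<n-1$.

In this article we remove the restriction on the codimension and determine what happens for arbitrary targets. Throughout, $M\subset\C^n$ is a smooth Levi non-degenerate hypersurface of signature $\ell\geq1$, so that $n\geq2\ell+1$. For $z=(z_-,z_+)\in\C^\ell\times\C^{n-1-\ell}$ and $w\in\C$, we put
$$
\|z\|^2_\ell=-|z_-|^2+|z_+|^2,\qquad \rho_0=2\re w+\|z\|_\ell^2,\qquad \HH^n_\ell=\{\rho_0=0\}.
$$

Like \cite{HZ2,HZhu}, our treatment of hyperquadric targets uses rescaling. We rescale the function $A\rho$ rather than the map. Its limits exist in any codimension, and $R$ and $\nu$ cannot increase in the limit (compare the degeneration of ranks in~\cite{DL}). Known rigidity theorems for hyperquadrics then force every limit of $A$ to be a single square, up to sign. The main work is to deduce from this that the $G_j$ have a common factor wherever $A$ vanishes. The result is as follows.

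\begin{theorem}\label{sos thm}
Let $G_1,\ldots,G_R$ be linearly independent holomorphic functions near $p\in M$ such that
$$
K=-|G_1|^2-\cdots-|G_\nu|^2+|G_{\nu+1}|^2+\cdots+|G_R|^2
$$
vanishes on $M$. Suppose that $\nu\leq2\ell$ or $R\leq2n-1$. Then the $G_j$ have a common holomorphic factor $h$ such that $K/|h|^2$ is a defining function of $M$ near $p$.
\end{theorem}

Both bounds are sharp for all $n$ and $\ell$. Indeed, $(|z_1|^2+|z_{n-1}|^2)\rho_0$ has $\nu=2\ell+1$ and $R=2n$, and the conclusion fails for it at the origin.

Let $\hat\rho'(Z,\bar W)$ denote the polarized Taylor series of $\rho'$ at $F(p)$. The map $F$ is called \textit{transversally flat} at $p$ if $\hat\rho'(F(\cdot),\overline{F(p)})\equiv0$. For a real analytic $M'$, this says that the image of $F$ lies in the Segre variety of $F(p)$.

\begin{theorem}\label{quadric thm}
Let $F$ be a holomorphic map near $p\in M$ which sends $M$ into the hyperquadric $\HH^N_{\ell'}$ of signature $\ell'$ and is not totally degenerate.

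$(i)$ If $\ell'=\ell$, then $F$ is a CR transversal local embedding at $p$. Thus Conjecture~\ref{bh} holds for hyperquadric targets of every dimension.

$(ii)$ If $\ell'<2\ell$ or $N-n<n-1$, then near $p$ we have $A=|h|^2a$, with $h$ holomorphic and $a(p)\neq0$. In particular, $F$ is CR transversal or transversally flat at $p$.
\end{theorem}

The last alternative in $(ii)$ is due to Huang-Zhu~\cite{HZhu} when $N-n<n-1$. When $M$ is itself a hyperquadric, a Hopf lemma of this kind for small $\ell'-\ell$ was proved by Baouendi-Ebenfelt-Huang~\cite{BEH}.

For general targets the conjecture has to be corrected.

\begin{theorem}\label{counter thm}
Conjecture~\ref{bh} is false for all $\ell\geq1$, $n\geq2\ell+1$ and $N>n$, even when $M=\HH^n_\ell$, the target is real algebraic and $F$ is a quadratic polynomial map.
\end{theorem}

\begin{theorem}\label{hopf thm}
Let $M'\subset\C^N$ be any smooth Levi non-degenerate hypersurface of signature $\ell$, and let $F$ be a holomorphic map near $p\in M$ with $F(M)\subset M'$. The following are equivalent:

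$(i)$ $F$ is CR transversal at $p$;

$(ii)$ $F$ is an embedding near $p$;

$(iii)$ $\dim_pF^{-1}(F(p))<n-\ell$.

\noindent If these conditions fail, then $F$ is transversally flat at $p$.
\end{theorem}

\noindent\textbf{Remark.} For $\ell=0$, condition $(iii)$ would just say that $F$ is non-constant, so Theorem~\ref{hopf thm} extends the classical Hopf lemma to all signatures. The examples in Section~3 show that the bound $n-\ell$ is optimal, and that even a finite map need not be transversal if the target has signature $\ell+1$.

\section{Rescaling and the SOS problem on a hypersurface}

We begin with the two known results on hyperquadrics that will be needed. The first is due to Baouendi-Ebenfelt-Huang, and to Baouendi-Huang~\cite{BH} when $\ell'=\ell$. A treatment by orthogonal maps is given in~\cite{GN1}.

\begin{theorem}[{\cite[Theorem 1.1]{BEH}}]\label{beh}
Let $f$ be a CR transversal local holomorphic map sending an open piece of $\HH^n_\ell$ into $\HH^N_{\ell'}$, where $\ell'<2\ell$. Then, after composing with a projective automorphism of the target and up to the order of the components, $f=(z,\psi,\psi,0,\pm w)$, and $f$ pulls back the standard defining function of $\HH^N_{\ell'}$ to $\pm\rho_0$.
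\end{theorem}

The second is the first of the gaps found by Gao-Ng.

\begin{theorem}[{\cite[Theorem 2.8]{GN}}]\label{gn}
For $n\geq3$, the product of a non-degenerate Hermitian form on $\C^{n+1}$ with a non-zero Hermitian bihomogeneous polynomial has rank $n+1$ or at least $2n$.
\end{theorem}

We write the right hand side of Eq.(\ref{sos eq}) as $\langle G,G\rangle$, where $G=(G_1,\ldots,G_R)$ and $\langle\cdot,\cdot\rangle$ is a non-degenerate Hermitian form on $\C^R$ with $\nu$ negative eigenvalues.

\begin{definition}
A function $K$ is called \textbf{admissible} if it can be written as $\langle G,G\rangle$ with $G$ holomorphic and with $\nu\leq2\ell$ or $R\leq2n-1$.
\end{definition}

In either case, a null subspace of $\C^R$ has dimension at most $n-1$. When the $G_j$ are linearly independent, $R$ and $\nu$ are the rank and the number of negative eigenvalues of every sufficiently large truncation of the Hermitian matrix of Taylor coefficients of $K$. Hence a polynomial which is a coefficientwise limit of admissible functions is admissible. Holomorphic substitutions and multiplication by positive constants also preserve admissibility.

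Give $z$ weight 1 and $w$ weight 2, and let $\delta_r(z,w)=(rz,r^2w)$. If $K$ is admissible, then so is the part of lowest weight in its Taylor series, since this part is the limit of $r^{-j}K\circ\delta_r$ as $r\to0$ for a suitable $j$. Recall also that the Heisenberg translations are affine maps which preserve $\rho_0$ and act transitively on $\HH^n_\ell$.

\begin{proposition}\label{model}
Every non-zero admissible polynomial $K$ vanishing on $\HH^n_\ell$ equals $\pm|h|^2\rho_0$ for some holomorphic polynomial $h$.
\end{proposition}
\begin{proof}
Write $K=B\rho_0^d$, where $d\geq1$ and the polynomial $B$ does not vanish identically on $\HH^n_\ell$. After a Heisenberg translation, $B(0)\neq0$. The part of lowest weight in $K$ is then $B(0)\rho_0^d$, which is therefore admissible.

We have $\rho_0=\sum_{j=0}^n\pm|L_j|^2$, where the $L_j$ are linearly independent affine functions and $\ell+1$ of the signs are negative. The monomials of degree $d$ in the $L_j$ are linearly independent. The expansion of $\rho_0^2$ has at least $n+1$ positive squares and $(\ell+1)(n-\ell)\geq n+1$ negative squares, and higher powers have at least as many of each. Hence $d=1$.

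Write $K=\langle G,G\rangle$ with linearly independent polynomial components. Since $dK(0)\neq0$, we have $G(0)\neq0$, and $[G]$ is a CR transversal map near $0$ into the hyperquadric $\{\langle Z,Z\rangle=0\}\subset\mathbb P^{R-1}$. Its signature is $\ell'=\min(\nu,R-\nu)-1$. If $\nu\leq2\ell$, then $\ell'<2\ell$. If $R\leq2n-1$, then homogenization and Theorem~\ref{gn} give $R=n+1$. In that case $K$ has the same numbers of positive and negative squares as $B(0)\rho_0$, so $\ell'=\ell$.

Thus Theorem~\ref{beh} applies in both cases and gives $B=\pm|h|^2$ near $0$, with $h$ holomorphic and $h(0)\neq0$. Polarizing, we see that $h$ is a constant multiple of the polynomial $B(z,w;0,0)$.
\end{proof}

We now return to $M$, and choose the sign of $\rho$ so that its Levi form has $\ell$ negative eigenvalues. At each $q\in M$ there are holomorphic coordinates $(z,w)$ centered at $q$ in which
$$
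\rho=\rho_0+(\text{terms of weight}\geq3).
$$
One takes for $w$ the Levi polynomial of $\rho$ at $q$, and for $z$ linear functions which diagonalize the Levi form. We call these \textit{normal coordinates}. They can be chosen to depend continuously on $q$ and on the 2-jet of $\rho$, locally in these data. In normal coordinates, $r^{-2}\rho\circ\delta_r\to\rho_0$ in $C^\infty$ on compact sets as $r\to0$.

Suppose that $K=A\rho\not\equiv0$ is admissible. As $K$ is real analytic, the Taylor series of $A$ at $q$ is non-zero. By Proposition~\ref{model}, in normal coordinates at $q$ we have
\begin{equation}\label{lowest}
A=\pm|h_q|^2+(\text{terms of higher weight})
\end{equation}
for a non-zero holomorphic polynomial $h_q$, which is necessarily weighted homogeneous.

The next two lemmas will be used in both sections. The first is an instance of the maximum principle, and the second is a standard argument with Segre varieties.

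\begin{lemma}\label{crossing}
Let $X$ be an irreducible germ of a complex analytic set at $q\in M$ with $\dim X\geq n-\ell$. Then $X\cap M$ is not contained in a proper analytic subset of $X$.
\end{lemma}
\begin{proof}
Suppose it is. The complement of a proper analytic subset in a suitable representative of $X$ is connected and dense, so $\sigma\leq0$ on $X$ for $\sigma=\rho$ or $\sigma=-\rho$. The Levi form of $\sigma$ has at least $\ell$ positive eigenvalues. Hence, for large $C$, the function $\sigma+C\sigma^2$ is strictly plurisubharmonic near $q$ on some affine subspace of dimension $\ell+1$ through $q$. This subspace meets $X$ in a set containing a complex curve through $q$. On that curve $\sigma+C\sigma^2$ has a local maximum at $q$, which is impossible.
\end{proof}

\begin{lemma}\label{flat}
Let $F$ be holomorphic near $q\in M$, and let $\rho'$ be a smooth real function near $F(q)$ such that $\rho'\circ F=0$ on $M$. If $\dim_qF^{-1}(F(q))\geq1$, then $\hat\rho'(F(\cdot),\overline{F(q)})\equiv0$.
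\end{lemma}
\begin{proof}
Use normal coordinates at $q$ and solve the polarized formal equation $\hat\rho(z,w;\xi)=0$ as $w=\Theta(z,\xi)$, where $\xi\in\C^n$ stands for the conjugate variables. Since the Levi form is non-degenerate, the formal map $\xi\mapsto(\partial_z\Theta(0,\xi),\Theta(0,\xi))$ is invertible.

Let $\gamma(s)$ be a non-constant holomorphic curve in the fiber with $\gamma(0)=0$, and let $\bar\gamma(s)$ be the series with conjugate coefficients. Then $\theta(z,s):=\Theta(z,\bar\gamma(s))$ is different from $\theta(z,0)$. Put $\varphi=\hat\rho'(F(\cdot),\overline{F(q)})$. Polarizing Eq.(\ref{map eq}) and substituting $\xi=\bar\gamma(s)$ gives
$$
\varphi(z,\theta(z,s))=0.
$$
If $\varphi\neq0$, write $\varphi=(w-\theta(z,0))^k\varphi_1$ with $\varphi_1(z,\theta(z,0))\neq0$. Both factors remain non-zero under the substitution $w=\theta(z,s)$. This is a contradiction, because $\C[[z,s]]$ is an integral domain.
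\end{proof}

A small perturbation of $|h|^2$ need not have any zeros. The following analogue of Hurwitz's theorem shows that admissibility makes the zeros persist. Its proof uses a point selection in the manner of Zalcman's lemma~\cite{Za}.

\begin{proposition}\label{hurwitz}
Let $x\in\HH^n_\ell$, and let $A_0\not\equiv0$ be a real polynomial with $A_0(x)=0$. Suppose that real functions $A_k,\rho_k$ converge to $A_0,\rho_0$ in $C^\infty$ near $x$, and that each $A_k\rho_k$ is admissible. Then every neighborhood of $x$ contains a common zero of $A_k$ and $\rho_k$ for all large $k$.
\end{proposition}
\begin{proof}
Let $M_k=\{\rho_k=0\}$. Suppose that, along a subsequence, $A_k$ has no zero on $M_k$ in a fixed closed ball around $x$. Let $d$ be twice the order of vanishing of $A_0$ at $x$. We first find $q_k\in M_k$ such that $q_k\to x$, $a_k:=|A_k(q_k)|\to0$ and
\begin{equation}\label{selection}
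|A_k|\geq a_k/2\quad\text{on}\quad\{q\in M_k:|q-q_k|\leq a_k^{1/(2d)}\}.
\end{equation}
Start from any $x_k\in M_k$ with $x_k\to x$. Whenever (\ref{selection}) fails at the current point, move to a point at which it is violated. Each move at least halves $|A_k|$, so the total distance traveled is $O(|A_k(x_k)|^{1/(2d)})$, which tends to zero. The process stops because $|A_k|$ has a positive minimum on the part of $M_k$ in the closed ball.

Choose normal coordinates for $\rho_k$ at $q_k$, converging to normal coordinates at $x$. Let $b_{k,\alpha}$ be the Taylor coefficients of $A_k$ in these coordinates, and put
$$
\mu_k(r)=\max_{\mathrm{wt}(\alpha)\leq d}|b_{k,\alpha}|\,r^{\mathrm{wt}(\alpha)}.
$$
Then $\mu_k(0)=a_k$. Since $A_0$ has a non-zero Taylor coefficient of weight at most $d$ at $x$, there is $c>0$ such that $\mu_k(r)\geq cr^d$ for $0\leq r\leq1$ and large $k$. We can therefore choose $r_k>0$ with
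$$
\mu_k(r_k)=2a_k,\qquad r_k\leq(2a_k/c)^{1/d}=o\big(a_k^{1/(2d)}\big).
$$
In $(2a_k)^{-1}A_k\circ\delta_{r_k}$, the Taylor remainder of weight greater than $d$ is $O(r_k^{d+1}/a_k)=O(r_k)$ on compact sets, together with each of its derivatives. A subsequence thus converges in $C^\infty$ to a polynomial $A_\infty$. We have $|A_\infty(0)|=1/2$, while some coefficient of $A_\infty$ has modulus 1, so $A_\infty$ is not constant.

Since $r_k^{-2}\rho_k\circ\delta_{r_k}\to\rho_0$, the polynomial $A_\infty\rho_0$ is admissible. Proposition~\ref{model} gives $A_\infty=\pm|h|^2$ for a non-constant polynomial $h$. Every point of $\HH^n_\ell$ is a limit of points of $\delta_{r_k}^{-1}(M_k)$, so (\ref{selection}) implies that $|h|^2\geq1/4$ on all of $\HH^n_\ell$.

Now $\HH^n_\ell$ contains the complex lines $\C(\zeta,0)$ with $\|\zeta\|^2_\ell=0$ and their Heisenberg translates. The polynomial $h$ has no zero on these lines and so is constant along them. As $\ell\geq1$, their directions span the complex tangent space at each point. Hence $h$ is annihilated by all $(1,0)$ and $(0,1)$ vector fields tangent to $\HH^n_\ell$, and so by their brackets. It follows that $h$ is constant on $\HH^n_\ell$, and hence on $\C^n$, a contradiction.
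\end{proof}

We can now prove the factorization theorem.

\begin{proof}[Proof of Theorem~\ref{sos thm}]
Write $K=\langle G,G\rangle=A\rho$. It suffices to show that if $A(p)=0$, then the $G_j$ have a common factor vanishing at $p$. Indeed, division by such a factor preserves all the hypotheses, since its zero set is nowhere dense in $M$. It also lowers the order of vanishing of $G$ at $p$, so after finitely many divisions we reach $A(p)\neq0$.

Assume then that $A(p)=0$, and consider the complex analytic set
$$
\Sigma=\{q:\dim\mathrm{span}\big(G(q),\partial_1G(q),\ldots,\partial_nG(q)\big)\leq n-1\}.
$$

\textbf{Step 1.} \textit{Every zero $q$ of $A$ on $M$ lies in $\Sigma$.}

Use normal coordinates at $q$. The polynomial $h_q$ in (\ref{lowest}) has weight $m\geq1$, so $K$ begins with $\pm|h_q|^2\rho_0$, of weight $2m+2\geq4$. The entries of the Gram matrix of $G(q),\partial_1G(q),\ldots,\partial_nG(q)$ are the Taylor coefficients of $K$ of bidegree at most $(1,1)$. The corresponding monomials have weight less than 4, with the exception of $|w|^2$. That monomial does not occur either, since for $m=1$ the polynomial $h_q$ is a linear form in $z$. Thus these vectors span a null subspace, whose dimension is at most $n-1$.

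\textbf{Step 2.} \textit{We have $\dim_p\Sigma\geq n-1$.}

Use normal coordinates at $p$. Let $\Sigma_0$ be the weighted tangent cone of $\Sigma$, that is, the common zero set of the lowest weight parts of the holomorphic germs vanishing on $\Sigma$. Then $\dim\Sigma_0=\dim_p\Sigma$. This is seen as for the ordinary tangent cone: the ideal of germs of weight at least $2j$ lies between $\mathfrak m^{2j}$ and $\mathfrak m^j$, so the Hilbert-Samuel functions of the two filtrations have the same order of growth.

Let $m\geq1$ be the weight of $h_p$, and let $r_k\to0$. Apply Proposition~\ref{hurwitz} to $A_k=r_k^{-2m}A\circ\delta_{r_k}$ and $\rho_k=r_k^{-2}\rho\circ\delta_{r_k}$. Together with Step 1, it shows that every zero of $h_p$ on $\HH^n_\ell$ is a limit of points of $\delta_{r_k}^{-1}(\Sigma)$. Therefore
$$
\{h_p=0\}\cap\HH^n_\ell\subset\Sigma_0.
$$
Lemma~\ref{crossing}, applied to $\HH^n_\ell$ and an irreducible component of $\{h_p=0\}$ at the origin, now gives $\dim\Sigma_0\geq n-1$.

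\textbf{Step 3.} \textit{The map $G$ vanishes on a hypersurface through $p$.}

Let $X$ be an irreducible component of the germ $\Sigma$ with $\dim X\geq n-1$, and suppose that $G\not\equiv0$ on $X$. By Lemma~\ref{crossing}, there is $q\in X\cap M$ with $G(q)\neq0$, say $G_j(q)\neq0$. By the definition of $\Sigma$, the map $G/G_j$ has rank at most $n-2$ at the points of $X$ near $q$. Its fiber through $q$ therefore has positive dimension. Lemma~\ref{flat}, with $\rho'(Z)=\langle Z,Z\rangle$, gives $\langle G(\cdot),G(q)\rangle\equiv0$. This contradicts the linear independence of the components of $G$.

Hence $G\equiv0$ on $X$. In particular $X$ is a hypersurface, and its reduced equation is the required common factor.
\end{proof}

We note that a CR transversal map from $M$ is always a local embedding. Indeed, Eq.(\ref{map eq}) gives $\partial\rho'\circ dF=A(p)\partial\rho$ at $p$, so the kernel of $dF_p$ lies in $T^{1,0}_pM$. On that space $dF_p$ pulls back the Levi form of $\rho'$ to $A(p)$ times the Levi form of $\rho$, which is non-degenerate.

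\begin{proof}[Proof of Theorem~\ref{quadric thm}]
After a Heisenberg translation, we have $F=(f,g)$ with $F(p)=0$. The function
$$
K=2\re g+\|f\|^2_{\ell'}\not\equiv0
$$
has rank at most $N+1$ and at most $\ell'+1$ negative squares. Under either hypothesis of $(ii)$, Theorem~\ref{sos thm} gives $K=|h|^2\tilde\rho$, where $\tilde\rho$ is a real analytic defining function of $M$ with the same number of negative squares as $K$. If $h(p)\neq0$, then $F$ is CR transversal at $p$. If $h(p)=0$, then polarization gives $g=K(\cdot,\bar p)\equiv0$, so $F$ is transversally flat. This proves $(ii)$.

In the second case $K=\|f\|^2_{\ell'}$, so $\tilde\rho$ has at most $\ell'$ negative squares. On the other hand, its part of lowest weight in normal coordinates is a non-zero multiple of $\rho_0$, and so has at least $\ell+1$ negative squares. Thus $h(p)=0$ forces $\ell'>\ell$. Since $\ell<2\ell$, this proves $(i)$.
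\end{proof}

\section{General targets and the Hopf lemma}

The defining function of a general target can have additional negative squares of higher order, which its Levi signature does not detect. One such square is enough to produce a counterexample.

\begin{proof}[Proof of Theorem~\ref{counter thm}]
On $\C^{n+1}$, with coordinates $(x,y,Z_2,\ldots,Z_{n-1},W)$, let
$$
\rho'=2\re W+2\re(y\bar x)-|x|^4-\sum_{j=2}^{\ell}|Z_j|^2+\sum_{j=\ell+1}^{n-1}|Z_j|^2.
$$
The hypersurface $M'=\{\rho'=0\}$ is a graph and hence is connected. The block of its Levi form in the variables $x,y$ has determinant $-1$ everywhere. So the Levi form has $\ell$ negative and $n-\ell$ positive eigenvalues at every point. The map
$$
F(z,w)=(z_1,\ z_1w,\ z_1z_2,\ldots,z_1z_{n-1},\ 0)
$$
satisfies $\rho'\circ F=|z_1|^2\rho_0$. Thus it sends $\HH^n_\ell$ into $M'$ and is not totally degenerate, but at the origin it is neither CR transversal nor an embedding. For $N>n+1$, add positive squares to $\rho'$ and zero components to $F$.
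\end{proof}

Two variants show that Theorem~\ref{hopf thm} is sharp. For the first, take $x,y\in\C^\ell$ and
$$
\rho'=2\re W+2\re(y\cdot\bar x)-|x|^4+|Z|^2,\qquad(x,y,Z,W)=(z_-,\ wz_-,\ z_-\otimes z_+,\ 0).
$$
The target has signature $\ell$ and $\rho'\circ F=|z_-|^2\rho_0$. The fiber through the origin has dimension exactly $n-\ell$. For the second, take $x=(x_0,x')$ and $y$ in $\C^{1+\ell}$, and
\begin{gather*}
\rho'=2\re W+2\re(y\cdot\bar x)+(2\re x_0-|x'|^2)^3+|Z|^2,\\
(x,y,Z,W)=\big((w,z_-),\ 0,\ z_+^{\otimes3},\ 0\big).
\end{gather*}
The target has signature $\ell+1$ and the map is finite. The function $\rho'\circ F=(2\re w-|z_-|^2)^3+|z_+|^6$ vanishes on $\HH^n_\ell$ and has a critical point at the origin.

We turn to Theorem~\ref{hopf thm}. Its proof combines Hopf's barrier argument with the maximum principle for $q$-plurisubharmonic functions (cf.~\cite{HM}). Assume that $p=0$ and $F(0)=0$. Choose the signs so that the Levi forms of $\rho$ and $\rho'$ both have $\ell$ negative eigenvalues, and replace $\rho'$ by $\rho'+C\rho'^2$ with $C$ large. There are then linear coordinates $Z=(Z_-,Z_+)\in\C^\ell\times\C^{N-\ell}$ such that, near $0$, the complex Hessian of $\rho'$ is positive definite in the directions $Z_+$. Write
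$$
F=(F_-,F_+),\qquad u=\rho'\circ F.
$$
The function $u$ is plurisubharmonic on the fibers of $F_-$. Its complex Hessian is positive semidefinite on $\ker dF_-$, and so has at most $\ell$ negative eigenvalues at each point.

The main step is to show that $u$ has a sign on one side of $M$.

\begin{proposition}\label{side}
Suppose that $\dim_0F^{-1}(0)<n-\ell$. Then $u\leq0$ on $\{\rho<0\}$ near $0$, possibly after replacing $\rho$ by $-\rho$ if $n=2\ell+1$.
\end{proposition}
\begin{proof}
We distinguish two cases.

\textbf{Case I: $n\geq2\ell+2$.} In normal coordinates at $0$, let $\Pi$ be a small ball centered at $0$ in the subspace $\{z_-=0,\ w=0\}$. It has dimension $n-1-\ell\geq\ell+1$, and $\rho>0$ on its boundary sphere. If $q$ is close to $0$ and $\rho(q)<0$, then the boundary of
$$
D_q=(q+\Pi)\cap\{\rho<0\}
$$
lies in $M$. The analytic subset $\{F_-=F_-(q)\}$ of $D_q$ has positive dimension at each of its points. On it, $u$ is plurisubharmonic with boundary values zero. Hence $u(q)\leq0$.

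\textbf{Case II: $n=2\ell+1$.} Here the Levi forms of both $\rho$ and $-\rho$ have $\ell$ negative eigenvalues. Let $L_b(Z)$ be the Levi polynomial of $\rho'$ at $b$. By Taylor's formula, there are $c,C>0$ such that, for $Z$ and $b$ near $0$,
\begin{equation}\label{taylor}
\rho'(Z)\geq\rho'(b)+2\re L_b(Z)+c|Z-b|^2-C|Z_--b_-|^2.
\end{equation}
Put $g=L_0\circ F$.

We first claim that $F$ is finite at $0$. Otherwise Lemma~\ref{flat} shows that $g$ belongs to the ideal $(F_1,\ldots,F_N)^3$ in the ring of formal power series, and hence also in the ring of convergent series. So $g=O(|F|^3)$, and (\ref{taylor}) gives $u\geq c|F|^2/2$ on $F_-^{-1}(0)$ near $0$. An irreducible component $X$ of $F_-^{-1}(0)$ then has dimension at least $n-\ell$ and satisfies $X\cap M\subset F^{-1}(0)$. By Lemma~\ref{crossing}, $X\subset F^{-1}(0)$, contrary to the hypothesis. This proves the claim.

By (\ref{taylor}) and the claim, the germ $Y=\{g=0,\ F_-=0\}$ meets $M$ only at $0$. Lemma~\ref{crossing} gives $\dim Y\leq\ell$. We can thus choose a linear map $\pi:\C^n\to\C^\ell$ such that
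$$
\Psi=(g,F_-,\pi):(\C^n,0)\longrightarrow(\C^{\ell+1}\times\C^\ell,0)
$$
is finite. Take a proper representative with $\Psi^{-1}(0)=\{0\}$. For a small polydisc $P\subset\C^{\ell+1}$ and a small ball $B\subset\C^\ell$, both centered at $0$, the set $U=\Psi^{-1}(P\times B)$ is a connected branched covering of $P\times B$. Let
$$
B^*=B\setminus\tfrac12\bar B,\qquad P^*=\{(t,s)\in P:\ 2\re t>C|s|^2\},\qquad\mathcal H=(P\times B^*)\cup(P^*\times B),
$$
where $t\in\C$ and $s\in\C^\ell$. Since $Y\cap M=\{0\}$, the set $\Psi^{-1}(P\times B^*)$ is disjoint from $M$ once $P$ is small enough. By (\ref{taylor}), $u>0$ on $\Psi^{-1}(P^*\times B)$. Hence $\Psi^{-1}(\mathcal H)$ is disjoint from $M$.

Next, $\Psi^{-1}(\mathcal H)$ is connected. To see this, let $V$ be one of its components, of degree $k$ over $\mathcal H$. Let $\lambda$ be a linear function separating the points of some unramified fiber of $\Psi$ in $U$. The polynomial
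$$
Q(y,T)=\prod_{v\in V\cap\Psi^{-1}(y)}(T-\lambda(v)),
$$
in which points are counted with multiplicity, is monic of degree $k$ in $T$ and has coefficients holomorphic on $\mathcal H$. They extend to $P\times B$ by Hartogs' theorem. The function $Q(\Psi,\lambda)$ vanishes on $V$, and hence on $U$. So $\lambda$ takes at most $k$ values on each fiber. This means that $k$ is the full degree of $\Psi$, and $V=\Psi^{-1}(\mathcal H)$.

We may therefore choose the sign of $\rho$ so that $\rho>0$ on $\Psi^{-1}(\mathcal H)$. Let $q$ be close to $0$ with $u(q)>0$, and let $Y_q$ be an irreducible component through $q$ of
$$
\{v\in U:\ L_{F(q)}(F(v))=0,\ F_-(v)=F_-(q)\}.
$$
By (\ref{taylor}), $u\geq u(q)>0$ on $Y_q$, so $Y_q$ is disjoint from $M$. If $q$ is close enough to $0$, then $(g,F_-)$ maps $Y_q$ into $\frac12P$. Since $\dim Y_q\geq\ell\geq1$, the set $Y_q$ is not compact, and so it must meet $\Psi^{-1}(P\times B^*)$. As $Y_q$ is connected, we get $\rho(q)>0$. This completes Case II.
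\end{proof}

\begin{proof}[Proof of Theorem~\ref{hopf thm}]
We have seen that $(i)$ implies $(ii)$, and $(ii)$ clearly implies $(iii)$. If $(iii)$ fails, then $F$ is transversally flat by Lemma~\ref{flat}. It remains to show that $(iii)$ implies $(i)$.

By the upper semicontinuity of fiber dimension, all fibers of $F$ near $0$ have dimension less than $n-\ell$. It follows that $u$ has no local maximum near $0$. Indeed, suppose that it has one at $q$, and let $X$ be an irreducible component at $q$ of the fiber of $F_-$. The plurisubharmonic function $u|_X$ is constant. Since $\rho'$ is strictly plurisubharmonic in $Z_+$, the map $F_+$ is then constant on $X$. So $X$ lies in a fiber of $F$, although $\dim X\geq n-\ell$. Together with Proposition~\ref{side}, this gives
\begin{equation}\label{strict}
u<0\quad\text{on }\{\rho<0\}\text{ near }0.
\end{equation}

Denote the variable in $\C^n$ by $\zeta$. For large $C_1$ and small $\varepsilon>0$, the complex Hessian of
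$$
\psi=\rho-C_1\rho^2+\varepsilon|\zeta|^2
$$
has at least $\ell+1$ negative eigenvalues on a small closed ball $\{|\zeta|\leq r\}$. Let $D=\{|\zeta|<r,\ \psi<0\}$. On $\bar D\setminus\{0\}$ we have $\rho<0$, and hence $u<0$ by (\ref{strict}). In particular, $u$ has a negative upper bound on $\bar D\cap\{|\zeta|=r\}$, while $u\leq0=\psi$ on the rest of $\partial D$. So there is $t>0$ such that $u\leq t\psi$ on $\partial D$.

At an interior maximum of $u-t\psi$, the complex Hessian of $u$ would have at least $\ell+1$ negative eigenvalues, which is impossible. Therefore $u\leq t\psi$ on $D$. An initial segment of the inner normal to $M$ at $0$ lies in $D$, and $u(0)=\psi(0)=0$. Differentiating along this segment gives $A(0)\geq t>0$. Thus $F$ is CR transversal at $0$.
\end{proof}

\end{document}
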